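# Langlands duality for q-difference modules at roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $q$ be a root of unity. We show that the skew field of the spherical double affine Hecke algebra extends to an Azumaya algebra over a multiplicative Hitchin system. Its modules are derived equivalent to coherent sheaves on a moduli space of $q$-difference modules, over the whole Hitchin base.

## Contents

Introduction

1. The quantum torus and spectral curves
2. The two moduli spaces
3. Separation of variables
4. The equivalence

A. Appendix

References

List of notations

## Introduction

Varagnolo and Vasserot [VV] realize the spherical double affine Hecke algebra (DAHA) of $GL_g$, at suitable roots of unity, as the global sections of an Azumaya algebra on the Hilbert scheme of $g$ points in $(\mathbb C^\times)^2$. This is a characteristic zero counterpart of a theorem of [BFG] in characteristic $p$.

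In characteristic $p$ the Azumaya property has a further consequence. Bezrukavnikov and Braverman [BB] deduce from it a geometric Langlands equivalence for $GL_n$ over the locus of smooth spectral curves. Groechenig [Gr] extends it to integral spectral curves, and Bezrukavnikov and Travkin [BT] relate it to opers. Elliott and Pestun [EP] have conjectured a Langlands duality in which connections are replaced by $q$-difference modules and the Hitchin system by its multiplicative version. In this paper we prove such a duality at roots of unity.

Fix a root of unity $q$, of any order $l$, and a lattice polygon $\Delta$ with $g\geqslant1$ interior lattice points. Fix generic coefficients on the boundary of $\Delta$, in the sense of section 1.2. These data yield the following spaces:

- an affine space $B$ of spectral curves with Newton polygon $\Delta$, and their compactified Jacobian $M\to B$,
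- a moduli space $\mathrm{Loc}\to B$ of $q$-difference modules,
- an affine space $\mathrm{Op}\subset\mathrm{Loc}$ of scalar $q$-difference operators with Newton polygon $\Delta$, which we call opers.

If $\Delta$ is a rectangle of height $r$, then $M$ is a multiplicative Hitchin system for $GL_r$ on $\mathbb P^1$, described by its spectral data. For general $\Delta$ these are the spectral data of the integrable systems in [GK]. The variety $M$ is birational to the Hilbert scheme. Hence the skew field $\mathbf D$ of the spherical DAHA of $GL_g$ is a central simple algebra over the function field of $M$. It contains the quantum Hamiltonians $H_m$ of [ER], [BaT].

**Theorem.**

(a) *The skew field $\mathbf D$ is the generic fiber of an Azumaya algebra $\mathfrak D$ on $M$.*

(b) *There is an equivalence $D^b(\mathrm{Coh}(\mathrm{Loc}))\simeq D^b(\mathrm{Coh}(\mathfrak D))$. It takes points to Hecke eigenmodules and $\mathcal O_{\mathrm{Op}}$ to $\mathfrak D$.*

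(c) *The algebra $H^0(M,\mathfrak D)$ is the polynomial ring in the $g$ quantum Hamiltonians, and $H^i(M,\mathfrak D)$ is free of rank $\binom gi$ over it.*

See 4.2.1 and 4.3.1 for the precise statements. No spectral curve is removed from the base, and there is no condition on $l$.

The general strategy is that of [BB], [Gr], [BT]. The geometric input is Arinkin's autoduality of compactified Jacobians [A]. Its use for exchanging torsors and gerbes is familiar from [DP], [ADM], [Gr]. For $g=1$ related equivalences are in Rains' work [R]. The relation between Jacobian fibrations and Hilbert schemes is in [GNR], and part (c) is modelled on [FT].

The new point is to identify the gerbe dual to $\mathrm{Loc}$ with the DAHA. This is done in three steps:

- we extend the quantum torus to an Azumaya algebra on a surface in which the spectral curves are complete,
- we prove that the symmetric power of the universal oper is a free module of rank one over the symmetric power of this algebra,
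- we recover $\mathfrak D$ from the Fourier-Mukai transform of the opers.

The second step is a form of Sklyanin's separation of variables [S]. The linear algebra behind it is Atkinson's multiparameter spectral theory [At].

We do not treat $q$ of infinite order, or groups other than $GL_r$. The conjecture of [EP] is therefore not settled in general. The quantization of $M$ used here is the one given by separation of variables, and we do not compare it with the quantizations given by quantum affine algebras or cluster algebras.

Section 1 contains the first step above. In section 2 we construct $M$ and $\mathrm{Loc}$. Sections 3 and 4 contain the second and third steps. Three technical proofs are in the appendix.

## 1. The quantum torus and spectral curves

### 1.1. The reduced norm

We work over $\mathbb C$. Let $\mathbf A$ be the algebra generated by $X^{\pm1},Y^{\pm1}$ with $YX=qXY$. It is a domain with center $\mathbb C[x^{\pm1},y^{\pm1}]$, where $x=X^l$ and $y=Y^l$. It is an Azumaya algebra of degree $l$ over the torus $S=\operatorname{Spec}\mathbb C[x^{\pm1},y^{\pm1}]$. Let $\mathrm{Nrd}$ be its reduced norm.

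For $m=(m_1,m_2)\in\mathbb Z^2$ set
$$Z^m=X^{m_1}Y^{m_2},\qquad z^m=x^{m_1}y^{m_2}.$$
Thus $(Z^m)^l=\pm z^m$. Newton polygons refer to the basis $Z^m$ in $\mathbf A$ and to the basis $z^m$ in $\mathcal O(S)$. If $F$ is a face of the Newton polygon of $P$, let $P_F$ be the sum of the terms of $P$ lying on $F$.

**1.1.1. Lemma.**

(a) *If $P\neq0$ then $P$ and $\mathrm{Nrd}(P)$ have the same Newton polygon, and $\mathrm{Nrd}(P)_F=\mathrm{Nrd}(P_F)$ for each face $F$.*

(b) *We have $\mathrm{Nrd}(Z^m)=\pm z^m$. If $m$ is primitive and $u=Z^m$ then $\mathrm{Nrd}(u-a)=\pm(u^l-a^l)$ for $a\in\mathbb C$.*

*Proof:* (b) If $m$ is primitive, then $u$ is conjugate to $qu$. So its eigenvalues on a simple module are all the $l$-th roots of $u^l$. This gives the second formula, and the first one follows by multiplicativity.

(a) The reduced norm of $\sum a_mZ^m$ is homogeneous of degree $l$ in the $a_m$. It commutes with the automorphisms that rescale $X$ and $Y$. So a product of $l$ coefficients can contribute only to the monomial $z^m$ where $m$ is the average of their indices. This average lies on a face only if all the indices do. The vertex terms are nonzero by (b). ∎

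### 1.2. Opers and the Hitchin base

Let $\Delta$ be a convex lattice polygon, let $I$ be its set of interior lattice points, and assume that $g=|I|\geqslant1$. Fix
$$P_0=\sum_{m\in\partial\Delta\cap\mathbb Z^2}a_mZ^m$$
with $a_m\ne0$ at the vertices. Orient $\partial\Delta$. For an edge $e$, let $m_e$ be its initial vertex and $\varepsilon_e$ its primitive direction vector. We have
$$(P_0)_e=Z^{m_e}\varphi_e(Z^{\varepsilon_e})$$
for a polynomial $\varphi_e$ with $\varphi_e(0)\ne0$. Let $R$ be the family of pairs $(e,a)$ where $a$ is a root of $\varphi_e$, counted with multiplicity. We say that $P_0$ is *generic* if

- for each $e$ the roots of $\varphi_e$ are simple and have distinct $l$-th powers,
- we have $\prod_{(e,a)\in R'}a^{2l}\neq1$ for each nonempty proper subset $R'\subset R$.

For $h\in\mathbb C^I$ put $P_h=P_0+\sum_{m\in I}h_mZ^m$. Let $\mathrm{Op}\simeq\mathbb A^g$ be the space of these operators. By 1.1.1 the part $f_0$ of $\mathrm{Nrd}(P_h)$ lying on $\partial\Delta$ does not depend on $h$. Let $B\simeq\mathbb A^g$ be the space of Laurent polynomials $f_b=f_0+\sum_{m\in I}b_mz^m$. The reduced norm is a morphism
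$$\nu:\mathrm{Op}\to B.$$
The following is proved in section A.1.

**1.2.1. Proposition.**

(a) *The generic $P_0$ form a dense open set.*

(b) *If $P_0$ is generic then $f_b$ is irreducible for every $b\in B$.*

(c) *The map $\nu$ is finite and flat of degree $l^g$.*

From now on $P_0$ is generic.

### 1.3. The surface $U$

Fix $(e,a)\in R$. Complete $\varepsilon_e$ to a basis $(\varepsilon_e,\eta_e)$ of $\mathbb Z^2$ such that $\Delta\subset m_e+\mathbb R\varepsilon_e+\mathbb R_{\geqslant0}\eta_e$. Set
$$u=Z^{\varepsilon_e},\qquad v=Z^{\eta_e},\qquad w=v^{-1}(u-a).$$
Let $\mathbf A_{e,a}\subset\mathbf A$ be the subalgebra generated by $u^{\pm1},v,w$. The following is proved in section A.2.

**1.3.1. Lemma.** *We have $v^lw^l=\pm(u^l-a^l)$. The algebra $\mathbf A_{e,a}$ is Azumaya of degree $l$ over $U_{e,a}=\operatorname{Spec}\mathbb C[u^{\pm l},v^l,w^l]$.*

The surface $U_{e,a}$ is the union of $S$ and the affine line $\{v^l=0\}$. Glue the $U_{e,a}$ along $S$ and call the result $U$. The algebras $\mathbf A_{e,a}$ glue to an Azumaya algebra $\mathfrak A$ on $U$.

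Let $\bar S$ be the projective toric surface of $\Delta$. Then $U$ is obtained by blowing up the boundary points $(u^l,v^l)=(a^l,0)$ of $\bar S$ and removing the strict transform of the boundary. It is smooth and quasi-projective. The form $d\log x\wedge d\log y$ extends to a nowhere vanishing 2-form on $U$.

### 1.4. Spectral curves

Let $\mathcal L$ be the line bundle on $U$ which is trivial on $S$ and is generated on $U_{e,a}$ by $v^lz^{m_e}$. The $f_b$ and the $z^m$, $m\in I$, are sections of $\mathcal L$. Let $\mathcal C\subset U\times B$ be the zero scheme of $f_b$, and let $C_b$ be its fibers.

Let $P=h_0P_0+\sum_{m\in I}h_mZ^m$ with $h_0\in\mathbb C$. Write $\varphi_e(u)=(u-a)\psi(u)$. Then
$$P^{e,a}:=v^{-1}(Z^{m_e})^{-1}P\ \in\ h_0\,w\psi(u)+\mathbb C\langle u^{\pm1},v\rangle\ \subset\ \mathbf A_{e,a}.\tag{1.4.1}$$
We call $P$ on $S$, and $P^{e,a}$ on $U_{e,a}$, the *local forms* of $P$. Up to sign, their reduced norms are the local expressions of the section $\mathrm{Nrd}(P)$ of $\mathcal L$.

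The local forms of $P_h$ generate a sheaf of left ideals of $\mathfrak A$. Let $\mathcal E_h$ be the quotient. So $\mathcal E_h(S)=\mathbf A/\mathbf AP_h$. These modules form a sheaf $\mathcal E_{\mathrm{Op}}$ on $U\times\mathrm{Op}$, generated by the section $1$.

**1.4.2. Proposition.**

(a) *The family $\mathcal C\to B$ is flat and projective. Its fibers are integral, of arithmetic genus $g$, with planar singularities. It has a section $\sigma$ in the smooth locus of the fibers.*

(b) *We have $\mathcal L|_{C_b}\simeq\omega_{C_b}$, and the $z^m$, $m\in I$, form a basis of its global sections.*

(c) *The sheaf $\mathcal E_{\mathrm{Op}}$ is a sheaf on $\mathcal C\times_B\mathrm{Op}$ and is flat over $\mathrm{Op}$. Its fiber $\mathcal E_h$ is torsion free of rank $l$ on $C_{\nu(h)}$.*

*Proof:* (a), (b) Consider the curve $f_b=0$ in $\bar S$. It avoids the torus fixed points. By 1.1.1 and genericity it meets the boundary transversally, exactly at the points blown up in section 1.3. Near these points their ideal is generated on the curve by $v^l$. So the family of these curves is isomorphic to $\mathcal C$. Any of the boundary points gives a section $\sigma$. Integrality follows from 1.2.1(b).

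Adjunction on $U$ gives $\mathcal L|_{C_b}\simeq\omega_{C_b}$. Since $H^0(\bar S,\omega_{\bar S})=H^1(\bar S,\omega_{\bar S})=0$, adjunction on $\bar S$ shows that the residues of the forms
$$z^mf_b^{-1}\,d\log x\wedge d\log y,\qquad m\in I,$$
form a basis of $H^0(\omega_{C_b})$.

(c) Étale locally $\mathfrak A$ is a matrix algebra. Then $\mathcal E_{\mathrm{Op}}$ is a sum of $l$ copies of the cokernel of an $l\times l$ matrix whose determinant is an equation of $C_{\nu(h)}$. The determinant kills the cokernel. The matrix is injective for each $h$, which gives flatness. For fixed $h$ the cokernel has projective dimension one on a smooth surface, so it has no associated closed point. It has length one at the generic point of the curve, because the determinant has a simple zero there. ∎

## 2. The two moduli spaces

### 2.1. Reminder on compactified Jacobians

Let $M\to B$ be the fine moduli space of torsion free sheaves of rank one and degree zero on the curves $C_b$, trivialized along $\sigma$. It is projective and flat over $B$. Its fibers are integral local complete intersections of dimension $g$, see [AK], [AIK]. The open subset $J\subset M$ of line bundles is smooth over $B$ and dense in each fiber.

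If one of the sheaves $F,G$ is a line bundle, set
$$\langle F,G\rangle=\det R\Gamma(F\otimes G)\otimes\det R\Gamma(F)^{-1}\otimes\det R\Gamma(G)^{-1}\otimes\det R\Gamma(\mathcal O).$$
For distinct smooth points $p_1,\dots,p_k$ there is a canonical isomorphism
$$\langle F,\mathcal O(p_1+\dots+p_k-k\sigma)\rangle\simeq F_{p_1}\otimes\cdots\otimes F_{p_k}.\tag{2.1.1}$$
We use the following results of Arinkin, in their version for families. See [A, Theorems A and C, and section 6]. They hold after any étale base change of $B$.

**2.1.2. Theorem (Arinkin).**

(a) *The line bundle $\langle\ ,\ \rangle$ on $(J\times_BM)\cup(M\times_BJ)$ extends to a coherent sheaf $\mathcal P$ on $M\times_BM$. It is flat over both factors, with maximal Cohen-Macaulay fibers.*

(b) *Up to a line bundle from the base we have $\mathcal P(L\otimes F,G)\simeq\langle L,G\rangle\otimes\mathcal P(F,G)$ on $J\times_BM\times_BM$. The same holds in the second variable.*

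(c) *The integral functor with kernel $\mathcal P$ is an autoequivalence of $D^b(\mathrm{Coh}(M))$.*

The complement of the open set in (a) has codimension at least two in a Cohen-Macaulay scheme. Thus $\mathcal End(\mathcal P)=\mathcal O$. Since $M\to B$ is flat and proper with integral fibers, we get
$$\mathrm{pr}_{2*}\,\mathcal End(\mathcal P)=\mathcal O_M.\tag{2.1.3}$$

### 2.2. The space $M$ and the Hilbert scheme

Let $M^\circ\subset M$ be the open set of sheaves $G$ with $H^1(G(g\sigma))=0$. Let $\mathrm{Hilb}^\circ\subset\mathrm{Hilb}^g(U)$ be the open set of subschemes $\xi$ such that the $z^m$, $m\in I$, form a basis of $H^0(\mathcal L|_\xi)$.

**2.2.1. Proposition.** *We have $M^\circ\simeq\mathrm{Hilb}^\circ$. The variety $M$ is smooth and connected, of dimension $2g$.*

*Proof:* For $\xi\in\mathrm{Hilb}^\circ$, the condition $f_b|_\xi=0$ is an invertible linear system in $b$. So $\xi$ lies on a unique curve $C_b$. Let $\mathcal I_\xi\subset\mathcal O_{C_b}$ be its ideal. The curve is Gorenstein, so torsion free sheaves on it are reflexive and dualizing them commutes with base change. We have
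$$\chi(\mathcal I_\xi^\vee)=1,\qquad H^1(\mathcal I_\xi^\vee)^*=H^0(\mathcal I_\xi\otimes\omega_{C_b}).$$
By 1.4.2(b), for a subscheme $\xi\subset C_b$ of length $g$ the last space vanishes exactly when $\xi\in\mathrm{Hilb}^\circ$. So $\xi\mapsto\mathcal I_\xi^\vee(-g\sigma)$ maps $\mathrm{Hilb}^\circ$ to $M^\circ$.

Conversely, for $G\in M^\circ$ the space $H^0(G(g\sigma))$ is a line, compatibly with base change. Dualizing a generator identifies $G(g\sigma)^\vee$ with an ideal of colength $g$. This is the inverse morphism. In particular $M^\circ$ is smooth of dimension $2g$.

Now let $G\in M$ be arbitrary. Twist it by a large multiple of $\sigma$ to kill $H^1$. Then subtract, one at a time, smooth points where some global section does not vanish. The group $H^1$ remains zero, and we stop when $\chi=1$. This gives a line bundle $L$ of degree zero with $G\otimes L\in M^\circ$. Extend $L$ to a section of $J$ over an étale neighborhood in $B$. Translation by this section shows that $M$ is smooth at $G$. Finally $M$ is connected, because $B$ and the fibers are. ∎

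Let $M'\subset M^\circ$ be the open set where $\xi$ consists of $g$ distinct smooth points of $C_b$. It is nonempty, hence dense.

### 2.3. The space of $q$-difference modules

Let $\chi_0=\chi(\mathcal E_h)$, which does not depend on $h$. Since $\mathrm{Br}(B)=0$, we may fix a splitting $\sigma^*\mathfrak A=\mathcal End(\mathcal V_\sigma)$.

For a $B$-scheme $T$, let $\mathrm{Loc}(T)$ be the set of isomorphism classes of $T$-flat coherent $\mathfrak A$-modules $\mathcal E$ on $\mathcal C\times_BT$, equipped with an isomorphism of modules $\sigma^*\mathcal E\simeq(\mathcal V_\sigma)_T$. We require the fibers to be torsion free of rank $l$ and Euler characteristic $\chi_0$.

If $\mathcal E$ is such a module on $C_b$, then $\mathbb C(X)\otimes_{\mathbb C[X^{\pm1}]}\mathcal E(S)$ is a $q$-difference module, of rank equal to the height of $\Delta$. The operator $Y^l$ plays the role of the $p$-curvature, and $C_b$ is its spectral curve.

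**2.3.1. Proposition.** *There is an étale cover $\{B_i\}$ of $B$ and there are splittings $\mathcal V_i$ of $\mathfrak A$ over $\mathcal C\times_BB_i$ such that $F\mapsto\mathcal V_i\otimes F$ is an isomorphism*
$$M\times_BB_i\ \simeq\ \mathrm{Loc}\times_BB_i.$$
*Hence $\mathrm{Loc}$ is a smooth algebraic space, proper over $B$, with a universal module $\mathbb E$.*

*Proof:* The Brauer class of $\mathfrak A|_{\mathcal C}$ comes from $H^2(\mathcal C,\mu_l)$. Over the strict henselization of $B$ at a closed point $b$, proper base change identifies this group with $H^2(C_b,\mu_l)=\mathbb Z/l$. It is generated by the class of $\mathcal O(\sigma)$, which maps to zero in $H^2(\mathbb G_m)$. So splittings $\mathcal V_i$ exist étale locally on $B$.

By Morita equivalence the torsion free $\mathfrak A$-modules of rank $l$ are the $\mathcal V_i\otimes F$ with $F$ torsion free of rank one. We have
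$$\chi(\mathcal V_i\otimes F)=\chi(\mathcal V_i)+l\deg F.$$
Since $\nu$ is onto, this gives $\chi_0\equiv\chi(\mathcal V_i)$ modulo $l$. Twisting $\mathcal V_i$ by a multiple of $\sigma$ and by a line bundle from $B_i$, we may assume that $\chi(\mathcal V_i)=\chi_0$ and $\sigma^*\mathcal V_i\simeq\mathcal V_\sigma$. This gives the isomorphism. The objects classified by $\mathrm{Loc}$ have no nontrivial automorphisms, so $\mathrm{Loc}$ is an étale sheaf. The last claim follows. ∎

### 2.4. Opers as a subspace

Since $\mathrm{Pic}(\mathrm{Op})=0$, we may fix an isomorphism $\sigma^*\mathcal E_{\mathrm{Op}}\simeq\nu^*\mathcal V_\sigma$. We get a $B$-morphism $\iota:\mathrm{Op}\to\mathrm{Loc}$ with $\iota^*\mathbb E=\mathcal E_{\mathrm{Op}}$. The following is proved in section A.3.

**2.4.1. Proposition.** *The map $\iota$ is a closed embedding.*

## 3. Separation of variables

### 3.1. Symmetric powers

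Let $\Sigma_g$ be the symmetric group. Ordering the points of $\xi$ gives a $\Sigma_g$-torsor over $M'$, with maps $p_1,\dots,p_g$ to $\mathcal C$. The algebra $\bigotimes_kp_k^*\mathfrak A$ descends to an Azumaya algebra $\mathfrak A^{(g)}$ of degree $l^g$ on $M'$. In the same way, an $\mathfrak A$-module $\mathcal E$ on $\mathcal C\times_BT$ yields an $\mathfrak A^{(g)}$-module $\mathcal E^{(g)}$ on $T\times_BM'$.

The generic fiber of $\mathfrak A^{(g)}$ is the skew field
$$\mathbf D=\mathrm{Frac}(\mathbf A^{\otimes g})^{\Sigma_g}.$$
By [VV, Proposition 3.3.1] it is the skew field of fractions of the spherical DAHA of $GL_g$, for any Hecke parameter such that the symmetrizer is defined. Our $q$ is the square of the modular parameter of [VV].

### 3.2. The symmetric power of the universal oper

Write $\nu$ again for the finite flat map $\mathrm{Op}\times_BM\to M$.

**3.2.1. Proposition.** *The action on the section $1\otimes\dots\otimes1$ is an isomorphism of left $\mathfrak A^{(g)}$-modules*
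$$\mathfrak A^{(g)}\to\nu_*\,\mathcal E_{\mathrm{Op}}^{(g)}.$$

*Proof:* The points $p_k$ are smooth, so $\mathcal E_{\mathrm{Op}}^{(g)}$ is locally free of rank $l^g$. By 1.2.1(c) both sides are vector bundles of rank $l^{2g}$ on $M'$. It is enough to prove surjectivity on the fiber at a point $\xi=\{p_1,\dots,p_g\}$. Let $\mathfrak A_k$ be the fiber of $\mathfrak A$ at $p_k$, and put $\mathfrak A_\xi=\bigotimes_k\mathfrak A_k$.

Let $\mathbb P^g\supset\mathrm{Op}$ be the projective space of the operators $P=h_0P_0+\sum h_mZ^m$. By (1.4.1) the value at $p_k$ of a local form of $P$ is linear in $(h_0,h)$. Right multiplication by this value gives a two-term complex on $\mathbb P^g$
$$K(k)=\big(\mathfrak A_k\otimes\mathcal O(-1)\to\mathfrak A_k\otimes\mathcal O\big).$$
Set $K=K(1)\otimes\dots\otimes K(g)$. Its term $K_j$ is a sum of copies of $\mathcal O(-j)$, for $0\leqslant j\leqslant g$, and $K_0=\mathfrak A_\xi\otimes\mathcal O$.

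The complex $K$ is exact at $P$ unless the section $\mathrm{Nrd}(P)$ of $\mathcal L$ vanishes on all of $\xi$. If $h_0=0$, then by 1.1.1 this section is a nonzero linear combination of the $z^m$, $m\in I$. It does not vanish on $\xi$, because $\xi\in\mathrm{Hilb}^\circ$. So the homology of $K$ is supported on a closed subset of $\mathbb P^g$ which misses a hyperplane, that is, on a finite subset of $\mathrm{Op}$.

Since $K$ has length $g$, the acyclicity lemma of Peskine and Szpiro shows that it is a resolution of $\mathcal Q=H_0(K)$. The sheaves $\mathcal O(-j)$ have no cohomology for $1\leqslant j\leqslant g$. Therefore the map
$$\mathfrak A_\xi=H^0(K_0)\to H^0(\mathcal Q)$$
is bijective. The fiber of $\nu_*\mathcal E^{(g)}_{\mathrm{Op}}$ at $\xi$ is the space of sections of the restriction of $\mathcal Q$ to the scheme $\nu^{-1}(b)$, where $\xi\subset C_b$. It is a quotient of $H^0(\mathcal Q)$. ∎

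### 3.3. The quantum Hamiltonians

For $P\in\mathbf A$ let $P^{[k]}\in\mathbf A^{\otimes g}$ be $P$ placed in the $k$-th factor. The Hamiltonians of [ER], [BaT] are the solutions in $\mathrm{Frac}(\mathbf A^{\otimes g})$ of the system
$$P_0^{[k]}+\sum_{m\in I}(Z^m)^{[k]}H_m=0,\qquad k=1,\dots,g.\tag{3.3.1}$$
Entries in distinct rows of the matrix $((Z^m)^{[k]})$ commute, and its determinant is nonzero. So Cramer's rule applies and the solution is unique. Hence it is $\Sigma_g$-invariant and lies in $\mathbf D$.

**3.3.2. Corollary.** *The $H_m$ are regular on $M'$. Under the isomorphism in 3.2.1, the coordinate function $h_m$ acts by right multiplication by $H_m$.*

*Proof:* The function $h_m$ acts by an endomorphism of the left module $\mathfrak A^{(g)}$, hence by right multiplication by a section $H'_m$. The operators $P_h^{[k]}$ kill $1\otimes\dots\otimes1$. So the $H'_m$ satisfy (3.3.1). ∎

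## 4. The equivalence

### 4.1. The Azumaya algebra and the kernel

A subscript $i$ denotes base change to $B_i$. By 2.3.1 the sheaf $\mathcal P$ gives a sheaf $\mathcal P_i$ on $\mathrm{Loc}_i\times_{B_i}M_i$. Set
$$\mathcal W_i=\nu_*(\iota\times1)^*\mathcal P_i.$$
By 2.1.2(a) the sheaf $(\iota\times1)^*\mathcal P_i$ is flat over the smooth scheme $\mathrm{Op}_i$, with Cohen-Macaulay fibers of dimension $g$. So it is Cohen-Macaulay of dimension $2g$. The map $\nu$ is finite and $M$ is smooth of dimension $2g$. Hence $\mathcal W_i$ is a vector bundle on $M_i$. Its rank is $l^g$. Put
$$\mathfrak D_i=\mathcal End(\mathcal W_i^\vee),\qquad\mathcal K_i=\mathcal W_i^\vee\otimes\mathcal P_i.$$

**4.1.1. Proposition.**

(a) *These data glue to an Azumaya algebra $\mathfrak D$ on $M$ and a $\mathfrak D$-module $\mathcal K$ on $\mathrm{Loc}\times_BM$.*

(b) *Over $M'$ there are compatible isomorphisms $\mathfrak D\simeq\mathfrak A^{(g)}$ and $\mathcal K\simeq\mathbb E^{(g)}$.*

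*Proof:* (a) Over $B_{ij}=B_i\times_BB_j$, the splittings $\mathcal V_i,\mathcal V_j$ differ by a line bundle of degree zero. By 2.1.2(b) there is a line bundle $N$ on $M_{ij}$ and an isomorphism
$$\phi:\mathcal P_j\to N\otimes\mathcal P_i.$$
It induces an isomorphism $\mathcal W_j\to N\otimes\mathcal W_i$, hence isomorphisms $\mathfrak D_j\to\mathfrak D_i$ and $\mathcal K_j\to\mathcal K_i$.

By (2.1.3), two pairs $(N,\phi)$ and $(N',\phi')$ differ by an isomorphism $N\to N'$. This isomorphism cancels in $\mathfrak D_i$ and in $\mathcal K_i$. So the gluing maps do not depend on the pair, and the same holds over any open subset of $M$. The composite of two pairs is again such a pair. The cocycle condition follows.

(b) Let $F$ be the universal sheaf on $\mathcal C\times_BM$. Over $B_i$ we have $\mathbb E=\mathcal V_i\otimes F$. By (2.1.1), over $M'_i$ we get
$$\mathbb E^{(g)}\simeq\mathcal U_i\otimes\mathcal P_i,\qquad\mathcal U_i=\mathcal V_i^{(g)},\qquad\mathfrak A^{(g)}=\mathcal End(\mathcal U_i).$$
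Restrict the first isomorphism to the opers and apply $\nu_*$. By 3.2.1 we obtain an isomorphism of $\mathcal End(\mathcal U_i)$-modules
$$\mathcal U_i\otimes\mathcal U_i^\vee\simeq\mathcal U_i\otimes\mathcal W_i.$$
It comes from a unique isomorphism $\mathcal W_i^\vee\simeq\mathcal U_i$. This identifies $(\mathfrak D_i,\mathcal K_i)$ with $(\mathfrak A^{(g)},\mathbb E^{(g)})$ over $M'_i$.

Over $M'_{ij}$, the identification $\mathcal U_j\otimes\mathcal P_j\simeq\mathcal U_i\otimes\mathcal P_i$ is $\mathfrak A^{(g)}$-linear. By Morita equivalence it is given by a pair $(N,\phi)$ with $\mathcal U_i=\mathcal U_j\otimes N$. By (a) we may compute the gluing maps with this pair. So the local identifications agree on overlaps. ∎

### 4.2. The main theorem

Consider the functor
$$\Phi:D^b(\mathrm{Coh}(\mathrm{Loc}))\to D^b(\mathrm{Coh}(\mathfrak D)),\qquad\mathcal F\mapsto R\mathrm{pr}_{2*}(\mathcal K\otimes^L\mathrm{pr}_1^*\mathcal F).$$
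Let $\mathcal C^{\mathrm{sm}}\subset\mathcal C$ be the smooth locus of the fibers. The Hecke map is
$$\mathfrak a:\mathcal C^{\mathrm{sm}}\times_BM\to M,\qquad(p,G)\mapsto G(p-\sigma).$$

**4.2.1. Theorem.**

(a) *The Azumaya algebra $\mathfrak D$ has degree $l^g$ and generic fiber $\mathbf D$. Any Azumaya algebra on $M$ with this generic fiber is Morita equivalent to $\mathfrak D$.*

(b) *The functor $\Phi$ is an equivalence.*

(c) *We have $\Phi(\iota_*\mathcal O_{\mathrm{Op}})\simeq\mathfrak D$. The $H_m$ are global sections of $\mathfrak D$, and $\Phi$ takes multiplication by $h_m$ to right multiplication by $H_m$.*

(d) *There is an invertible $(\mathfrak A\boxtimes\mathfrak D,\mathfrak a^*\mathfrak D)$-bimodule $\mathcal B$ on $\mathcal C^{\mathrm{sm}}\times_BM$ with the following property. For each point $\mathcal E\in\mathrm{Loc}$, the image under $\Phi$ of its skyscraper sheaf is a $\mathfrak D$-module $\mathrm{Aut}_{\mathcal E}$ such that*
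$$\mathcal B\otimes_{\mathfrak a^*\mathfrak D}\mathfrak a^*\mathrm{Aut}_{\mathcal E}\simeq\mathcal E\boxtimes\mathrm{Aut}_{\mathcal E},\qquad\mathrm{Aut}_{\mathcal E}|_{M'}\simeq\mathcal E^{(g)}.$$

*Proof:* (a) The first claim follows from 4.1.1(b). The second holds because the Brauer group of a smooth variety injects into that of its function field.

(b) The kernel is flat over both factors, and both projections are proper. By Grothendieck duality $\Phi$ has the right adjoint
$$\mathcal M\mapsto R\mathrm{pr}_{1*}R\mathcal Hom_{\mathfrak D}(\mathcal K,\mathrm{pr}_2^!\mathcal M).$$
The two functors, the unit and the counit commute with étale base change on $B$. Over $B_i$ the functor $\Phi$ is the equivalence in 2.1.2(c), followed by the Morita equivalence $\mathcal W_i^\vee\otimes-$. So the adjoint preserves bounded coherent complexes, and the unit and counit are isomorphisms.

(c) By flatness we have $\Phi(\iota_*\mathcal O_{\mathrm{Op}})=\nu_*(\iota\times1)^*\mathcal K$. Over $B_i$ this is $\mathcal W_i^\vee\otimes\mathcal W_i=\mathfrak D_i$, compatibly with the gluing maps. So $h_m$ acts by right multiplication by a global section of $\mathfrak D$. Over $M'$ this identification is the one in 3.2.1, by the construction in 4.1.1(b). Hence the section is $H_m$, by 3.3.2.

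(d) By flatness $\mathrm{Aut}_{\mathcal E}$ is the fiber of $\mathcal K$ at $\mathcal E$. So the second isomorphism follows from 4.1.1(b). Let $\pi$ be the projection of $\mathrm{Loc}\times_B\mathcal C^{\mathrm{sm}}\times_BM$ along $\mathrm{Loc}$. Set
$$\mathcal B=\pi_*\mathcal Hom_{\mathcal O}\big((1\times\mathfrak a)^*\mathcal K,\ \mathbb E\otimes\mathcal K\big).$$
We work over $B_i$ and ignore line bundles pulled back by $\pi$. By (2.1.1) and 2.1.2(b) we have $(1\times\mathfrak a)^*\mathcal P_i\simeq F\otimes\mathcal P_i$, where $F$ is invertible over $\mathcal C^{\mathrm{sm}}$. Thus
$$(1\times\mathfrak a)^*\mathcal K_i\simeq\mathfrak a^*\mathcal W_i^\vee\otimes F\otimes\mathcal P_i,\qquad\mathbb E\otimes\mathcal K_i\simeq\mathcal V_i\otimes\mathcal W_i^\vee\otimes F\otimes\mathcal P_i.$$
By (2.1.3) and flat base change we get $\mathcal B_i\simeq\mathcal Hom(\mathfrak a^*\mathcal W_i^\vee,\mathcal V_i\otimes\mathcal W_i^\vee)$. This bimodule is invertible, and the evaluation map
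$$\pi^*\mathcal B\otimes_{\mathfrak a^*\mathfrak D}(1\times\mathfrak a)^*\mathcal K\to\mathbb E\otimes\mathcal K$$
is an isomorphism. Now restrict it to the point $\mathcal E$. ∎

### 4.3. Consequences

**4.3.1. Corollary.**

(a) *The assignment $h_m\mapsto H_m$ is an algebra isomorphism $\mathcal O(\mathrm{Op})\to H^0(M,\mathfrak D)$. The module $H^i(M,\mathfrak D)$ is free of rank $\binom gi$.*

(b) *For each oper $h$ we have $\mathrm{Aut}_{\mathcal E_h}\simeq\mathfrak D/\sum_m\mathfrak D(H_m-h_m)$.*

(c) *The degree of any multisection of $\mathrm{Loc}\to B$ is divisible by $l^g$. So the opers form a multisection of minimal degree.*

*Proof:* (a) Let $\mathcal N$ be the normal bundle of the closed embedding $\iota$. Since $\mathrm{Op}$ is affine, 4.2.1(b), (c) give
$$H^i(M,\mathfrak D)=\mathrm{Ext}^i_{\mathfrak D}(\mathfrak D,\mathfrak D)\simeq\mathrm{Ext}^i_{\mathrm{Loc}}(\iota_*\mathcal O,\iota_*\mathcal O)=H^0(\mathrm{Op},\textstyle\bigwedge^i\mathcal N).$$
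The bundle $\mathcal N$ has rank $g$, and it is trivial by the Quillen-Suslin theorem.

(b) The fiber of $\mathcal K$ at $\iota(h)$ is obtained from $\nu_*(\iota\times1)^*\mathcal K=\mathfrak D$ by specializing the coordinates of $\mathrm{Op}$ to $h$.

(c) Let $T\subset\mathrm{Loc}$ be an integral closed subspace which is generically finite of degree $d$ over $B$. At the generic point of $M$, the object $\Phi(\mathcal O_T)$ is a $\mathbf D$-module of dimension $d\,l^g$ over the center. Since $\mathbf D$ is a skew field of dimension $l^{2g}$, we get $l^g\mid d$. ∎

**4.3.2. Remark.** Under the hypotheses of [VV, Theorem 4.2.1], the Azumaya algebra constructed there on $\mathrm{Hilb}^g(S)$ has generic fiber $\mathbf D$. So it is Morita equivalent to $\mathfrak D$ over $\mathrm{Hilb}^g(S)\cap\mathrm{Hilb}^\circ$. Its Brauer class is therefore the restriction of the gerbe dual to the space of $q$-difference modules.

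## A. Appendix

### A.1. Proof of 1.2.1

(a) The product of the roots of $\varphi_e$ is the ratio of the coefficients at the two ends of $e$, up to a root of unity depending only on $e$ and $q$. So the roots can be prescribed freely, subject to one relation fixing their total product. On this irreducible hypersurface, neither the ratio of two roots nor the product over a nonempty proper subset of $R$ is constant.

(b) Assume that $f_b=f_1f_2$, where neither factor is a monomial. By 1.1.1 the roots of the edge polynomials of $f_b$ are the numbers $\pm a^l$, $(e,a)\in R$. They are distributed between $f_1$ and $f_2$, and each factor receives at least one. Along an edge, the product of the roots belonging to $f_1$ is, up to sign, the ratio of two consecutive vertex coefficients of $f_1$. So the product over all edges is $\pm1$. This contradicts genericity.

(c) The $g$ components of $\nu$ have degree at most $l$ in $h$. Their parts of degree $l$ are the coefficients of $\mathrm{Nrd}(\sum_Ih_mZ^m)$. By 1.1.1 these have no common zero other than $h=0$. So they form a homogeneous system of parameters, and $\mathcal O(\mathrm{Op})$ is free of rank $l^g$ over $\mathcal O(B)$. ∎

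### A.2. Proof of 1.3.1

We have $v^{-1}uv=\kappa u$ with $\kappa=q^{\pm1}$. Hence
$$vw=u-a,\qquad wv=\kappa u-a,\qquad v^lw^l=\prod_{k=0}^{l-1}(\kappa^ku-a)=\pm(u^l-a^l).$$
In particular $w^l$ is central. The monomials $v^iw^j$ span the algebra generated by $v$ and $w$. They are linearly independent, because $v^iw^j$ is $v^{i-j}$ times a polynomial of degree $j$ in $u$. So this algebra is free of rank $l^2$ over $\mathbb C[v^l,w^l]$. Inverting $u^l$, we see that $\mathbf A_{e,a}$ is free of rank $l^2$ over the smooth surface $U_{e,a}$.

Where $v^l\ne0$ it is the quantum torus on $u,v$. Where $w^l\neq0$ it is the quantum torus on $u,w$. So it is Azumaya outside one point. The non-Azumaya locus of a free algebra $\mathbf R$ is the zero set of the determinant of $\mathbf R\otimes\mathbf R^{\mathrm{op}}\to\mathrm{End}(\mathbf R)$. It has pure codimension one, so here it is empty. ∎

### A.3. Proof of 2.4.1

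*Step 1:* We prove that $H^0(\mathcal E_h)=\mathbb C\cdot1$.

For a face $F$ of $\Delta$, let $\Lambda_F$ be the set of lattice points of the cone spanned by $\Delta-F$, and let $m_F$ be a lattice point of $F$. Define coherent sheaves $\mathfrak A'$, $\mathfrak J'$ on $\bar S$ by their sections over the chart of $F$:
$$\mathfrak A':\ \mathrm{span}\{Z^m;\ m\in\Lambda_F\},\qquad\mathfrak J':\ \mathrm{span}\{Z^m;\ m\in\Lambda_F-m_F\}.$$
Right multiplication by $P_h$ embeds $\mathfrak J'$ into $\mathfrak A'$. Let $\mathcal E'$ be the cokernel.

As complexes of vector spaces, the toric Čech complexes of $\mathfrak A'$ and $\mathfrak J'$ are those of $\mathcal O_{\bar S}$ and of the inverse of the ample line bundle attached to $\Delta$. Hence $H^0(\mathfrak A')=\mathbb C$ and $H^1(\mathfrak J')=0$, see [CLS, Theorem 9.2.7]. So $H^0(\mathcal E')$ is spanned by $1$.

We have $\mathcal E'=\mathcal E_h$ over $S$. At a vertex $F$, the element $(Z^{m_F})^{-1}P_h$ is a nonzero scalar plus a nilpotent in the fiber of $\mathfrak A'$ at the fixed point. So $\mathcal E'$ vanishes near the fixed points. Elsewhere $\mathfrak A'$ and $\mathfrak J'$ are locally free, so $\mathcal E'$ has no associated closed point. Along the boundary component of an edge $e$ we have
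$$\mathcal E'/v\mathcal E'=\mathbb C[u^{\pm1}]/(\varphi_e(u)).$$
Thus $\mathcal E'$ is a torsion free sheaf on the curve $C_{\nu(h)}$.

By genericity, $a$ is a simple root of $\varphi_e$ and is the only one with $l$-th power $a^l$. So at the point $(e,a)$ we have $(u-a)\mathcal E'\subset v\mathcal E'$. In other words the stalk of $\mathcal E'$ there is stable under $w$. It is also stable under $u^{\pm1},v$ and it contains $1$. So it contains the stalk of $\mathcal E_h$. Hence $\mathcal E_h\subset\mathcal E'$, and the claim follows.

*Step 2:* The map $\iota$ is finite, because $\nu$ is finite and $\mathrm{Loc}$ is separated over $B$. So it is enough to show that it is injective on $T$-points, for $T$ the spectrum of a finite dimensional local algebra.

Let $h,h'\in\mathrm{Op}(T)$ and assume that $\mathcal E_h\simeq\mathcal E_{h'}$. By flatness and step 1, the global sections of either module are free of rank one over $\mathcal O(T)$, with basis $1$. So the isomorphism takes $1$ to a unit multiple of $1$. Restricting to $S$ we get
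$$P_{h'}-P_h=QP_h,\qquad Q\in\mathbf A\otimes\mathcal O(T).$$
The vertex coefficients of $P_h$ are nonzero scalars. So if $Q\ne0$, the Newton polygon of $QP_h$ contains a translate of $\Delta$. But $P_{h'}-P_h$ is supported in the interior of $\Delta$. Thus $Q=0$ and $h=h'$. ∎

## List of notations

1.1: $\mathbf A$, $S$, $Z^m$, $z^m$, $\mathrm{Nrd}$.

1.2: $\Delta$, $I$, $g$, $P_h$, $R$, $\mathrm{Op}$, $B$, $f_b$, $\nu$.

1.3: $u$, $v$, $w$, $U$, $\bar S$, $\mathfrak A$.

1.4: $\mathcal L$, $\mathcal C$, $C_b$, $\sigma$, $\mathcal E_h$, $\mathcal E_{\mathrm{Op}}$.

2.1–2.4: $M$, $J$, $\mathcal P$, $M^\circ$, $M'$, $\mathrm{Loc}$, $\mathcal V_i$, $\mathbb E$, $\iota$.

3.1–3.3: $\mathfrak A^{(g)}$, $\mathcal E^{(g)}$, $\mathbf D$, $H_m$.

4.1–4.2: $\mathcal W_i$, $\mathfrak D$, $\mathcal K$, $\Phi$, $\mathfrak a$, $\mathcal B$, $\mathrm{Aut}_{\mathcal E}$.
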